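\documentclass[oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[width=0.75\paperwidth]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dirac}{\boldsymbol{\delta}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\p}{\partial}
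\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[Landau and Lenard--Balescu equations from Newtonian particles]
{Derivation of the Landau and Lenard--Balescu equations from Newtonian particles with vanishing noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the three-dimensional spatially homogeneous Landau equation from $N$ point charges interacting through the Coulomb force, with no cutoff and no prescribed collision rule. The Newtonian dynamics is perturbed only by a Brownian motion of the positions, whose strength $\kappa$ may vanish like a small power of $N$. On the time scale $N/\log(1/\kappa)$, the empirical velocity distribution converges at an explicit rate to the Landau solution, for large data, as long as this solution is regular and Penrose stable. For radial data the result holds on every kinetic time interval. For smooth potentials, the same proof yields the nonlinear Lenard--Balescu equation, including dynamical screening. The proof combines a comparison with independent particles on short time windows, a duality method for the fluctuation field, and energy estimates for a finite-volume collision operator.
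\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Landau and Lenard--Balescu equations}

The velocity distribution of a homogeneous plasma is expected to follow the Landau equation \cite{Landau}
\begin{equation}\label{eq:landau}
\p_\tau f=Q_{\rm L}(f):=\nabla\cdot\int_{\R^3}\frac{\Pi(v-v_*)}{|v-v_*|}\big(f(v_*)\nabla f(v)-f(v)\nabla f(v_*)\big)\ud v_*,
\qquad \Pi(z)=\Id-\frac{z\otimes z}{|z|^2}.
\end{equation}
This equation neglects the polarization of the medium. To describe that effect, let $w(k)$ be the Fourier transform of the pair potential. Write $e_\xi(v)=e^{-\ii\xi\cdot v}$ and $\hat\nu(\xi)=\jb{\nu,e_\xi}$ for a finite measure $\nu$. For $\theta\in S^2$ and $\im\zeta>0$, define the susceptibility and the dielectric function by
\begin{equation}\label{eq:dielectric}
\chi_\theta[\nu](\zeta)=-\int\frac{\nu(\mathrm{d}v)}{(\zeta-\theta\cdot v)^2}=\int_0^\infty s\,e^{\ii\zeta s}\hat\nu(s\theta)\ud s,
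\qquad \epsilon[\nu](k,\zeta)=1+w(k)\chi_{k/|k|}[\nu](\zeta).
\end{equation}
The Lenard--Balescu equation \cite{Balescu,Lenard} is
\begin{equation}\label{eq:LB}
\begin{gathered}
\p_\tau f=Q_{\rm LB}(f):=\nabla\cdot\int_{\R^3}\mathbb B[f](v,v_*)\big(f(v_*)\nabla f(v)-f(v)\nabla f(v_*)\big)\ud v_*,\\
\mathbb B[f](v,v_*)=\int_{\R^3}\frac{\pi\,w(k)^2\,k\otimes k\;\dirac_0(k\cdot(v-v_*))}{|\epsilon[f](k,k\cdot v/|k|+\ii0)|^2}\,\frac{\mathrm{d}k}{(2\pi)^3}.
\end{gathered}
\end{equation}

Both equations are meant to describe the accumulated effect of interparticle forces over very long times. Kac's program \cite{Kac} replaces these forces by random collisions, so that the collision kernel is an input of the particle model. That program is now well understood for the Landau equation \cite{FLW,FW1,FW2}. Our aim is to start from the forces and to obtain the kernel as an output.

\subsection{The particle system}

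We place $N$ particles on the torus $(\R/L\Z)^3$ and set $\Z_L=\frac{2\pi}{L}\Z^3\setminus\{0\}$. Their positions and velocities solve
\begin{equation}\label{eq:sde}
\ud X^i_t=V^i_t\ud t+\sqrt{2\kappa}\ud B^i_t,\qquad
\ud V^i_t=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t)\ud t,\qquad
K(x)=-\sum_{k\in\Z_L}\ii\,w(k)\,k\,e^{\ii k\cdot x},
\end{equation}
where the $B^i$ are independent Brownian motions. For $\kappa=0$ these are Newton's equations. We consider two cases.
\begin{itemize}
\item[(C)] \emph{Coulomb force.} Here $L=2\pi$ and $w(k)=g|k|^{-2}$, with $g>0$ fixed.
\item[(S)] \emph{Smooth potential.} Here $w=\hat\phi$ for a fixed real radial Schwartz function $\phi\not\equiv0$, and $L\to\infty$. The pair potential is then the periodization of $\phi/n$, where $n=N/L^3$ is the number of particles per unit volume.
\end{itemize}
In case (C) the Laplacian of the periodic potential is constant away from the origin. By It\^o's formula, the total energy minus a multiple of $t$ is a local martingale. Since the energy is bounded below, it cannot explode in finite time. Hence particles never meet, and \eqref{eq:sde} is globally well posed.

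Initially all positions and velocities are independent, and independent of the $B^i$. The positions are uniform, and the velocities have a density $f_0$ in the Schwartz class. We study
\[
\mu_t=\frac1N\sum_{i=1}^N\dirac_{V^i_t}
\]
in the distance $d(\nu,\nu')=\sup\{\jb{\nu-\nu',\psi}:\|\psi\|_\infty\le1,\ \|\nabla\psi\|_\infty\le1\}$.

\subsection{Main results}

Let $\jb v=(1+|v|^2)^{1/2}$ and $\|h\|_{s,\ell}^2=\sum_{|\beta|\le s}\|\jb v^\ell\p^\beta h\|_{L^2}^2$. Let $(f_\tau)_{0\le\tau\le T}$ be a solution of \eqref{eq:landau} or \eqref{eq:LB} made of probability densities and starting from $f_0$. We call it \emph{regular} if $\sup_\tau\|f_\tau\|_{12,6}<\infty$. We call it \emph{stable} if Penrose's condition \cite{Penrose} holds uniformly: for some $c_0\in(0,1]$,
\begin{equation}\label{eq:penrose}
|\epsilon[f_\tau](k,\zeta)|\ge c_0\qquad\text{for all }0\le\tau\le T,\ \im\zeta>0,\ k\ne0.
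\end{equation}
Here $k\in\Z^3$ in case (C), and $k\in\R^3$ in case (S).

Our first theorem concerns point charges.

\begin{theo}[Landau equation from the Coulomb force]\label{the:coulomb}
There is an absolute constant $\alpha>0$ with the following property. In case {\rm(C)}, let $f$ be a regular and stable solution of \eqref{eq:landau} on $[0,T]$. Then, whenever $N^{-\alpha}\le\kappa\le1/2$,
\[
\E\sup_{0\le\tau\le T}d(\mu_{t_N\tau},f_\tau)\le\frac{C}{\log(1/\kappa)},
\qquad t_N=\frac{N}{\pi^2g^2\log(1/\kappa)},
\]
where $C$ depends only on $g$, $T$ and $f$.
\end{theo}

For a smooth potential there is no Coulomb logarithm, and screening survives in the limit.

\begin{theo}[Lenard--Balescu equation from a smooth potential]\label{the:LB}
There is an absolute constant $\alpha>0$ with the following property. In case {\rm(S)}, let $f$ be a regular and stable solution of \eqref{eq:LB} on $[0,T]$. Then, whenever $2\le\kappa^{-1}\le L\le N^\alpha$,
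\[
\E\sup_{0\le\tau\le T}d(\mu_{t_N\tau},f_\tau)\le C\kappa,\qquad t_N=n=N/L^3,
\]
where $C$ depends only on $\phi$, $T$ and $f$.
\end{theo}

Neither theorem requires closeness to equilibrium or a short kinetic time. Smooth solutions of \eqref{eq:LB} were constructed by Duerinckx--Winter \cite{DW}, globally near a Maxwellian and locally away from it. For \eqref{eq:landau}, a Schwartz datum with a Gaussian upper bound has a unique global smooth solution, which is positive for $\tau>0$ and regular on every $[0,T]$. This is due to Guillen--Silvestre \cite{GS}; see \cite{HY} for the weighted Sobolev theory near $\tau=0$. It leads to the following unconditional statement.

\begin{cor}[Propagation of chaos on every kinetic time interval]\label{cor:chaos}
In case {\rm(C)}, let $f_0$ have a Gaussian upper bound, and let $T>0$. Assume either that $f_0$ is radial and positive and $g>0$ is arbitrary, or that $g\le g_0$ for a suitable $g_0(f_0,T)>0$. Then the estimate of Theorem \ref{the:coulomb} holds. In particular, if $N^{-\alpha}\le\kappa\to0$, the law of $(V^1_{t_N\tau},\dots,V^j_{t_N\tau})$ converges weakly to $f_\tau^{\otimes j}$ for every $j\ge1$ and $\tau\le T$.
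\end{cor}

\begin{rem}
The noise does not act on the velocities, and it leaves no trace in the limit equation. In case {\rm(C)} it does set the Coulomb logarithm: modes with $|k|>1/\kappa$ diffuse faster than they are transported, so $\kappa$ plays the role of the smallest effective impact parameter. The force itself is not regularized.
\end{rem}

\begin{rem}
Although it vanishes, the noise is essential to the proof. It erases the memory of the positions within a time of order $L^2/\kappa$, which is much shorter than $t_N$. The deterministic problem $\kappa=0$ is not solved here. The exponent $\alpha$ given by the proof is small, and we have not optimized it.
\end{rem}

\subsection{Discussion on the duality method}

Feng--Liu--Wang \cite{FLW} prove a law of large numbers for Kac's system by transporting test functions backward along a linear equation. We use this idea on two time scales.

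On the fast scale, the spatial Fourier modes of the empirical measure have size $N^{-1/2}$, and the velocities evolve through their products, of size $N^{-1}$. We transport test functions along the Vlasov equation linearized at the current \emph{empirical} velocity distribution. Each mode then becomes a stochastic integral whose covariance can be computed exactly. This covariance is a finite-volume version $Q_N$ of the Lenard--Balescu operator.

On the slow scale, we transport test functions along the linear diffusion whose coefficients are those of $Q_N$ at $\mu_t$. This produces a smooth density $\bar f$ which is very close to $\mu_t$. The step is needed because Penrose's condition involves derivatives of the velocity distribution, and weak convergence alone does not preserve it. We then compare $\bar f$ with $f$ by energy estimates that are uniform in $N$, $L$ and $\kappa$.

The Coulomb singularity is handled by a third observation. During one fast time window each velocity changes by about $N^{-1/2}$. The \emph{total} Girsanov cost of replacing the $N$ trajectories by independent ones is therefore a small power of $N$. As a result, high moment bounds for independent particles carry over to the interacting system.

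\subsection{Related works}

For Kac's approximation of the Landau equation, see Carrapatoso \cite{Carrapatoso}, Fournier--Guillin \cite{FG} and Feng--Liu--Wang \cite{FLW} for Maxwellian molecules or hard potentials. The Coulomb kernel was treated by Feng--Wang \cite{FW1} and Tabary \cite{Tabary}, and then quantitatively by Feng--Wang \cite{FW2}. In all these works the Landau matrix is built into the particle dynamics.

Less is known when one starts from forces. Linear Landau equations were derived for a particle in a random field by Kesten--Papanicolaou \cite{KP} and D\"urr--Goldstein--Lebowitz \cite{DGL}, and the linearized equation was obtained near equilibrium by Le Bihan \cite{LeBihan}. For the nonlinear equation there are the consistency result of Bobylev--Pulvirenti--Saffirio \cite{BPS} and results on truncated hierarchies such as \cite{Winter}.

The closest works to Theorem \ref{the:LB} are those of Duerinckx \cite{Duerinckx} and Duerinckx--Saint-Raymond \cite{DSR}. They identify the Lenard--Balescu correction without noise, but on times much shorter than the kinetic time; \cite{DSR} reaches $N^r$ with $r<1/4$ near equilibrium. Duerinckx--Le Bihan \cite{DL} reach times of order $N$ for a tagged particle in a truncated model. We know of no earlier derivation of the nonlinear equation \eqref{eq:LB} on its own time scale, with or without noise, nor of \eqref{eq:landau} from Coulomb forces.

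Adding a vanishing noise to a Hamiltonian system is the strategy of Olla--Varadhan--Yau \cite{OVY} in hydrodynamics. Noise is also used for weakly coupled oscillators in \cite{LO} and for wave turbulence in \cite{ST}. Lemma \ref{lem:covariance} below is a rigorous form of the classical fluctuation computation of Klimontovich \cite{Klimontovich}. The Volterra equation in Lemma \ref{lem:dual} is standard in Landau damping \cite{MV}. The smoothing effect of averaging over wave directions appears in \cite{DW}, and Girsanov comparisons are a familiar tool for mean-field limits \cite{Lacker}.

\subsection{Outline of the article}

Section \ref{sec:operator} studies the operator $Q_N$ and contains no probability. Section \ref{sec:prelim} introduces a stopping time and compares the system with independent particles. Section \ref{sec:lln} shows that the empirical measure solves the equation generated by $Q_N$ up to a small error. Section \ref{sec:proof} proves the main results.

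Cases (C) and (S) are treated together, with the parameters
\begin{equation}\label{eq:parameters}
R=N^\alpha,\qquad T_0=R^4,\qquad D=N^{1/100},\qquad\Lambda=N^{1/10}.
\end{equation}
The constants $c,C$ do not depend on $N$, $L$, $\kappa$. We write $a\lesssim b$ for $a\le CR^{r}b$, where $r$ is an absolute exponent, independent of $\alpha$. In an $L^p$ estimate, $C$ may depend on $p$ but $r$ may not. Only finitely many exponents $r$ occur, and we fix $\alpha$ so that $\alpha\max(r,1)\le1/4000$ for all of them. Since $d\le2$, we may assume that $\kappa$ is small. Then $N$ is large, and so is $L$ in case (S).

\section{The finite-volume collision operator}\label{sec:operator}

For $k\in\Z_L$ we always write
\[
\theta=k/|k|,\qquad\delta=\kappa|k|\ge R^{-2},\qquad\gamma=\gamma_k=\kappa|k|^2\ge R^{-3}.
\]
In both cases $|w(k)|\le C\jb k^{-2}$ on $\Z_L$, so that
\begin{equation}\label{eq:sums}
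\sum_{|k|\le\Lambda}|k||w(k)|\lesssim\Lambda^2,\qquad\sum_kw(k)^2\lesssim1,\qquad\sum_{|k|>\Lambda}w(k)^2\lesssim\Lambda^{-1}.
\end{equation}
Put $Z=g^2\log(1/\kappa)/(8\pi)$ in case (C) and $Z=1$ in case (S). Then $t_N=N/(L^3Z)$ and $N\lesssim t_N\lesssim N$. Define a measure $\fm$ on $\Z_L$ by
\[
\int F\ud\fm=\frac{\pi}{ZL^3}\sum_{k\in\Z_L}|k|\,w(k)^2F(k).
\]

Let $\nu_\theta$ be the image of $\nu$ under $v\mapsto\theta\cdot v$. Let $P_\delta$ be the Poisson kernel $\delta/(\pi(u^2+\delta^2))$, or the convolution with it, and $P_0=\Id$. Fix a smooth $\Gamma:\mathbb C\to(0,\infty)$, bounded together with all its derivatives, such that $\Gamma(z)=|z|^{-2}$ for $|z|\ge c_0/2$. We set
\begin{equation}\label{eq:ab}
\sfa_k(u)=\Gamma\big(\epsilon[\nu](k,u+\ii\delta)\big)P_\delta\nu_\theta(u),\qquad
\sfb_k(u)=\Gamma\big(\epsilon[\nu](k,u+\ii\delta)\big)(P_\delta\nu_\theta)'(u),
\end{equation}
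\[
A[\nu](v)=\int\theta\otimes\theta\,(P_\delta\sfa_k)(\theta\cdot v)\ud\fm,\qquad
b[\nu](v)=\int\theta\,(P_\delta\sfb_k)(\theta\cdot v)\ud\fm,\qquad\cC[\nu]=(A[\nu],b[\nu]).
\]
Finally,
\[
\cL[\nu]h=\nabla\cdot\big(A[\nu]\nabla h-b[\nu]h\big),\qquad Q_N(\nu)=\cL[\nu]\nu.
\]
Note that $A[\nu]\ge0$ when $\nu\ge0$.

\subsection{Estimates on the coefficients}

Let $\varpi=(\log(1/\kappa))^{-1/2}$ in case (C) and $\varpi=1/L$ in case (S). This small number measures the lack of isotropy of the lattice.

\begin{lem}[Distribution of the modes]\label{lem:modes}
Let $S(\theta_0,a)=\{k:\delta\le1,\ |\theta-\theta_0|\le a\}$ for $\theta_0\in S^2$. Then
\begin{equation}\label{eq:cap-upper}
\fm(S(\theta_0,a))\le C(a^2+\varpi^2),\qquad\int_{\delta>1}\delta^{-1/2}\ud\fm\le C.
\end{equation}
Moreover, there is $a_N>0$ such that
\begin{equation}\label{eq:cap-lower}
\fm(S(\theta_0,a))\ge ca^2\quad\text{for }a_N\le a\le1,\qquad\int_{\delta\le1}\delta\ud\fm\ge ca_N.
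\end{equation}
\end{lem}

\begin{proof}
Let $r\ge\pi/L$ run over the powers of $2$, and let $w_r$ be the maximum of $|w|$ over the lattice points in the shell $r\le|k|<2r$. At most $CrL(1+arL)^2$ of these points satisfy $|\theta-\theta_0|\le a$. Hence
\[
\fm(S(\theta_0,a))\le\frac CZ\sum_{r\le1/\kappa}\big(L^{-2}r^2w_r^2+a^2r^4w_r^2\big),
\]
which gives the first bound in both cases. The second follows from the same count with $a=2$.

Conversely, a shell of radius $r$ and thickness proportional to $r$ contains at least $ca^2(rL)^3$ such points once $arL\ge C$. In case (S) we use one fixed shell on which $\hat\phi\ne0$, and take $a_N=C/L$. In case (C) we sum over $\kappa^{-1/2}\le r\le1/(2\kappa)$, and take $a_N=C\kappa^{1/2}$. The same shells bound the last integral from below by $c\kappa\ge c/L$ and by $c/\log(1/\kappa)$, respectively.
\end{proof}

We write $\|\cdot\|_{H^s_{\rm ul}}$ for the supremum of the $H^s$ norms over unit balls. The local Sobolev embedding gives
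\begin{equation}\label{eq:product}
\|Fh\|_{0,\ell}\le C\|F\|_{L^2_{\rm ul}}\|h\|_{2,\ell}.
\end{equation}

\begin{lem}[Regularity of the coefficients]\label{lem:coefficients}
If $\|h\|_{2,2},\|\tilde h\|_{2,2}\le M$, then, with $C=C(M)$,
\begin{gather}
\|\cC[h]\|_{C^9_b}\le C\|h\|_{11,2},\qquad
\|\cC[h]\|_{H^{12}_{\rm ul}}\le C\big(\|h\|_{12,2}+\varpi\|h\|_{13,2}\big),\label{eq:coef-high}\\
\|\cC[h]-\cC[\tilde h]\|_{L^2_{\rm ul}}\le C\big(\|h-\tilde h\|_{0,2}+\varpi\|h-\tilde h\|_{1,2}\big).\label{eq:coef-diff}
\end{gather}
For probability measures $\nu,\nu'$, the coefficients belong to $C_b^\infty$, and
\begin{equation}\label{eq:coef-weak}
\|\cC[\nu]\|_{C_b^{12}}\lesssim1,\qquad\|\cC[\nu]-\cC[\nu']\|_{C_b^{12}}\lesssim d(\nu,\nu').
\end{equation}
The contribution of the modes $|k|>\Lambda$ to $\cC[\nu]$ is $\lesssim\Lambda^{-1}$ in $C_b^{12}$.
\end{lem}

\begin{proof}
{\bf Step 1: A trace inequality.} We claim that
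\begin{equation}\label{eq:trace}
\int\|P_\delta h_\theta\|_{H^{s+1}(\R)}\ud\fm\le C\big(\|h\|_{s,2}+\varpi\|h\|_{s+1,2}\big).
\end{equation}
For $\delta>1$ we have $\|P_\delta h_\theta\|_{H^{s+1}}\le C\delta^{-1/2}\|h\|_{L^1}$ and $\|h\|_{L^1}\le C\|h\|_{0,2}$, so \eqref{eq:cap-upper} applies.

For $\delta\le1$, recall that $\widehat{h_\theta}(r)=\hat h(r\theta)$. Consider the measure on $\R^3$ given by
\[
F\longmapsto\int_{\delta\le1}\int_\R\jb r^2F(r\theta)\ud r\ud\fm.
\]
A line through the origin meets the unit ball centered at $\xi_0$ only if its direction lies within $C/\jb{\xi_0}$ of $\pm\xi_0/|\xi_0|$. By \eqref{eq:cap-upper}, this ball has measure at most $C(1+\varpi^2\jb{\xi_0}^2)$. We cover $\R^3$ by unit balls and use $H^2\subset L^\infty$ on each of them. This gives
\[
\int_{\delta\le1}\|h_\theta\|_{H^1}^2\ud\fm\le C\|\hat h\|_{H^2}^2+C\varpi^2\|\jb\xi\hat h\|_{H^2}^2\le C\|h\|_{0,2}^2+C\varpi^2\|h\|_{1,2}^2.
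\]
Apply this to $\p^\beta h$ for $|\beta|\le s$. Since $\fm(\delta\le1)\le C$, the Cauchy--Schwarz inequality yields \eqref{eq:trace}.

{\bf Step 2: Smooth densities.} The Cauchy--Schwarz inequality on planes gives $\|h_\theta\|_{H^s}\le C\|h\|_{s,2}$. Consider the triple $(P_\delta h_\theta,\,P_\delta h_\theta',\,\chi_\theta[h](\cdot+\ii\delta))$, which is linear in $h$. By \eqref{eq:dielectric} and Plancherel's theorem, its $H^s$ norm is at most $C\|P_\delta h_\theta\|_{H^{s+1}}$. In particular, it is bounded by $C\|h\|_{2,2}$ in $L^\infty$, and
\begin{equation}\label{eq:chi-bound}
\sup_{\theta,\,\im\zeta>0}|\chi_\theta[h](\zeta)|\le C\|h\|_{2,2}.
\end{equation}
The pair $(\sfa_k,\sfb_k)$ is a smooth function of this triple and vanishes at the origin. Moser's composition estimate therefore gives
\[
\|(\sfa_k,\sfb_k)[h]\|_{H^s}\le C\|P_\delta h_\theta\|_{H^{s+1}},\qquad
\|(\sfa_k,\sfb_k)[h]-(\sfa_k,\sfb_k)[\tilde h]\|_{L^2}\le C\|P_\delta(h-\tilde h)_\theta\|_{H^1}.
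\]
The function $v\mapsto F(\theta\cdot v)$ is bounded in $H^s_{\rm ul}$ by $C\|F\|_{H^s(\R)}$, and in $C_b^9$ by $C\|F\|_{H^{10}(\R)}$. Thus \eqref{eq:coef-high} and \eqref{eq:coef-diff} follow from \eqref{eq:trace}.

{\bf Step 3: Measures.} The kernels $P_\delta(u)$ and $(u+\ii\delta)^{-2}$, and their derivatives of order at most $14$, are $\lesssim\jb k^{-1}$. So $(\sfa_k,\sfb_k)$ is $\lesssim\jb k^{-1}$ in $C_b^{12}$, and so is its Lipschitz constant with respect to $d$. We sum over $k$ using \eqref{eq:sums}. Higher derivatives are bounded in the same way.
\end{proof}

\begin{lem}[Ellipticity]\label{lem:elliptic}
Let $h$ be a probability density with $\|h\|_{3,2}\le M$, and let $\nu$ be a probability measure with $d(\nu,h)\le N^{-1/2000}$. Then $A[\nu](v)\ge c\jb v^{-3}\Id$, with $c=c(M)>0$.
\end{lem}

\begin{proof}
The density $h$ is tight and Lipschitz, uniformly in terms of $M$. Hence $h\ge c$ on a ball $B(v_0,2r_1)$ with $|v_0|\le C$ and $c\le r_1\le1$. For $\delta\le1$ it follows that $P_\delta h_\theta(u)\ge c$ when $|u-\theta\cdot v_0|\le r_1$.

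Replacing $h$ by $\nu$ changes this quantity, and also $\epsilon(k,u+\ii\delta)$, by an amount $\lesssim d(\nu,h)$. By \eqref{eq:chi-bound} we get $\sfa_k[\nu](u)\ge c$ on the same interval. Thus, for $z=v-v_0$ and $|y|=1$,
\[
A[\nu](v)y\cdot y\ge c\int_{\delta\le1}(\theta\cdot y)^2\big(\one_{|\theta\cdot z|\le r_1}+\delta\jb z^{-2}\big)\ud\fm.
\]
Put $a=r_1/(4\jb z)$. If $a<a_N$, the second term contributes at least $ca_N\jb z^{-2}\ge c\jb z^{-3}$, by \eqref{eq:cap-lower} and the cubic symmetry of $\fm$.

If $a\ge a_N$, let $\Sigma=\{\theta_0\in S^2:|\theta_0\cdot z|\le3a|z|,\ |\theta_0\cdot y|\ge2a\}$. Its area is at least $4\pi a$. Integrating \eqref{eq:cap-lower} over $\theta_0\in\Sigma$ shows that the modes with $\delta\le1$ and $\operatorname{dist}(\theta,\Sigma)\le a$ have mass at least $ca$. They satisfy $|\theta\cdot z|\le r_1$ and $|\theta\cdot y|\ge a$. The first term therefore contributes at least $ca^3$.
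\end{proof}

\subsection{Energy estimates and consistency}

Let $(\cdot,\cdot)_{s,\ell}$ be the scalar product associated with $\|\cdot\|_{s,\ell}$.

\begin{lem}[Energy estimates]\label{lem:energy}
Let $\cL h=\nabla\cdot(A\nabla h-bh)$, where $A\ge0$ is symmetric, $A,b\in C_b^\infty$ and $\|(A,b)\|_{C_b^9}\le M$. Set
\[
\cD_{s,\ell}(h)=\sum_{|\beta|\le s}\int\jb v^{2\ell}A\nabla\p^\beta h\cdot\nabla\p^\beta h\ud v.
\]
For Schwartz $h$, $s\le8$ and $0\le\ell\le6$, with $C=C(M)$,
\begin{equation}\label{eq:energy-low}
(\cL h,h)_{s,\ell}\le-\tfrac12\cD_{s,\ell}(h)+C\|h\|_{s,\ell}^2,
\end{equation}
and the same bound holds for the adjoint $\cL^*$. Moreover,
\begin{equation}\label{eq:energy-top}
(\cL h,h)_{12,4}\le-\tfrac12\cD_{12,4}(h)+C\|h\|_{12,4}^2+C\|(A,b)\|_{H^{12}_{\rm ul}}\|h\|_{6,6}\|h\|_{13,2}.
\end{equation}
\end{lem}

\begin{proof}
For $\varrho=\jb v^{2\ell}$, integration by parts gives
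\[
\int\varrho\,h\,\cL h=-\int\varrho\,A\nabla h\cdot\nabla h+\frac12\int h^2\big(\nabla\cdot(A\nabla\varrho)+b\cdot\nabla\varrho-\varrho\,\nabla\cdot b\big).
\]
We apply this to $\p^\beta h$. The commutator $[\p^\beta,\cL]h$ is a linear combination of the terms
\[
\nabla\cdot\big(\p^{\beta'}\!A\,\nabla\p^{\beta-\beta'}h-\p^{\beta'}b\,\p^{\beta-\beta'}h\big),\qquad0\ne\beta'\le\beta.
\]

If $|\beta'|\le8$, we expand the divergence. The only terms with more than $|\beta|$ derivatives on $h$ are $\p_jA:H$, where $H=\nabla^2\p^{\beta-\beta'}h$ and $|\beta'|=1$. They are absorbed by $\cD_{s,\ell}$ through Oleinik's inequality \cite{OR},
\[
(\p_jA:H)^2\le C\|\nabla^2A\|_\infty\operatorname{tr}(HAH).
\]
To see this inequality, diagonalize $H$ and apply $|\p_jF|^2\le2\|\nabla^2F\|_\infty F$ to $F=Ay\cdot y\ge0$ for each eigenvector $y$. This proves \eqref{eq:energy-low}. The proof for $\cL^*\psi=\nabla\cdot(A\nabla\psi)+b\cdot\nabla\psi$ is identical.

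If $|\beta'|\ge9$, then $|\beta-\beta'|\le3$. We integrate the divergence by parts, split the weight as $\jb v^8=\jb v^2\jb v^6$, and use \eqref{eq:product}. This gives the last term of \eqref{eq:energy-top}.
\end{proof}

\begin{lem}[Consistency]\label{lem:consistency}
Let $f$ be as in Theorem \ref{the:coulomb} or Theorem \ref{the:LB}, and put $\fe_N=\sup_{\tau\le T}\|Q_N(f_\tau)-\p_\tau f_\tau\|_{0,4}$. Then $\fe_N\le C/\log(1/\kappa)$ in case {\rm(C)}, and $\fe_N\le C\kappa$ in case {\rm(S)}.
\end{lem}

\begin{proof}
Fix $\tau$. Define $\sfa,\sfb$ by \eqref{eq:ab} with $\nu=f$, but regard $\theta\in S^2$, $|w|\le C$ and $\delta\ge0$ as independent parameters. Put
\[
q(\theta,w,\delta)=\theta\cdot\nabla\big[(P_\delta\sfa)(\theta\cdot v)\,\theta\cdot\nabla f-(P_\delta\sfb)(\theta\cdot v)f\big].
\]
Then $Q_N(f)=\int q\ud\fm$. Using \eqref{eq:penrose} and $\int_{S^2}\theta\otimes\theta\,\dirac_0(\theta\cdot z)\ud\theta=\pi\Pi(z)/|z|$, we also have
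\begin{equation}\label{eq:limit-operators}
Q_{\rm LB}(f)=\pi\int_{\R^3}|k|\hat\phi(k)^2q(\theta,\hat\phi(k),0)\frac{\mathrm dk}{(2\pi)^3},\qquad
\pi Q_{\rm L}(f)=\int_{S^2}q(\theta,0,0)\ud\theta.
\end{equation}

The map $(\theta,\delta)\mapsto P_\delta f_\theta$ is bounded and Lipschitz with values in $H^{11}(\R)$. Indeed, $|e^{-\delta r}-e^{-\delta'r}|\le|\delta-\delta'|r$ for $r\geq0$, and rotating $\theta$ amounts to rotating $f$. As in Lemma \ref{lem:coefficients}, $P_\delta\sfa$ and $P_\delta\sfb$ are then bounded and Lipschitz in the three parameters, with values in $C_b^2$. Composition with $\theta\cdot v$ costs one power of $|v|$, which the weight on $f$ absorbs. So $q$ is bounded and Lipschitz for the norm $\|\cdot\|_{0,4}$. For $\delta>1$ we have in addition $\|q\|_{0,4}\le C\delta^{-1/2}$.

In case (S), setting $\delta=0$ costs $C\kappa\int|k|\ud\fm\le C\kappa$. What remains is a Riemann sum of mesh $2\pi/L$ for the first integral in \eqref{eq:limit-operators}, with error $C/L\le C\kappa$.

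In case (C), we discard the modes $|k|>1/\kappa$ and set $w=\delta=0$ in the others. This costs at most
\[
\frac C{\log(1/\kappa)}\Big(\sum_{|k|>1/\kappa}|k|^{-3}(\kappa|k|)^{-1/2}+\sum_{|k|\le1/\kappa}|k|^{-3}\big(|k|^{-2}+\kappa|k|\big)\Big)\le\frac C{\log(1/\kappa)}.
\]
What remains is
\[
\frac1{\pi\log(1/\kappa)}\sum_{0<|k|\le1/\kappa}|k|^{-3}q(\theta,0,0).
\]
The summand has gradient $O(|k|^{-4})$, so the sum equals $\log(1/\kappa)\int_{S^2}q(\theta,0,0)\ud\theta+O(1)$. The second identity in \eqref{eq:limit-operators} concludes the proof.
\end{proof}

\section{The stopping time and preliminary results}\label{sec:prelim}

\subsection{The stopping time}

Let $(\cF_t)$ be the filtration generated by the initial data and the Brownian motions. Bold letters such as $\bV=(V^1,\dots,V^N)$ denote vectors of $\R^{3N}$, with the Euclidean norm. For each realization, let $\bar f$ solve the linear equation
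\begin{equation}\label{eq:fbar}
\p_\tau\bar f_\tau=\cL[\mu_{t_N\tau}]\bar f_\tau,\qquad\bar f_0=f_0.
\end{equation}
Its coefficients are continuous in time with values in $C_b^\infty$, and the diffusion matrix is non-negative. By the classical theory of degenerate parabolic equations \cite{OR}, there is a unique solution that is continuous with values in the Schwartz class. It is a probability density, and it is adapted. The same theory applies to the backward adjoint equation.

Let $\sigma$ be the first time $t\le t_NT$ at which one of the following conditions fails, and let $\sigma=t_NT$ if none does. Here $\tau=t/t_N$.
\begin{itemize}
\item[(B1)] $|\bV_t-\bV_s|^2<D$ for all $s\in[(t-2T_0)_+,t]$.
\item[(B2)] $d(\mu_t,\bar f_\tau)<N^{-1/2000}$.
\item[(B3)] $\|\bar f_\tau-f_\tau\|_{11,2}<c_1$.
\end{itemize}
All these quantities are continuous in time, so $\sigma$ is a stopping time. The event $\{\sigma>0\}$ depends only on $\bV_0$.

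We call a probability measure $\nu$ \emph{admissible} if
\[
|\epsilon[\nu](k,\zeta)|\ge c_0/2\qquad\text{for all }k\in\Z_L\text{ and }\im\zeta\ge\delta/2.
\]
On this half-plane, $|\chi_\theta[\nu]-\chi_\theta[\nu']|\lesssim d(\nu,\nu')$. By \eqref{eq:penrose} and \eqref{eq:chi-bound}, we can therefore fix $c_1>0$ so small that $\mu_t$ is admissible for all $t<\sigma$. For a random variable $Y$ we write
\[
[Y]_{p,t}=\|\one_{t<\sigma}Y\|_{L^p(\Omega)}.
\]

\subsection{Comparison with independent particles}

In this subsection we fix $t_0\ge0$ and put
\[
I=[t_0,t_0+T_0],\qquad t_1=(t_0-T_0)_+,\qquad m=R^5D.
\]
Given $\mathbf v\in\R^{3N}$, let $Y^1,\dots,Y^N$ be independent Brownian motions on the torus, indexed by $I$, with diffusivity $\kappa$ and drifts $v^i$, and uniformly distributed at time $t_0$.

\begin{lem}[Change of measure]\label{lem:girsanov}
There is a process $\tilde\bX$, equal to $\bX$ on $I\cap[0,\sigma]$, such that for every measurable $G\ge0$,
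\[
\|G(\bV_{t_1},\tilde\bX|_I)\|_{L^m}\le C\sup_{\mathbf v}\|G(\mathbf v,\mathbf Y)\|_{L^{2m}}.
\]
\end{lem}

\begin{proof}
For $t_1\le s\le t_0+T_0$ put $\mathbf u_s=\one_{s<\sigma}(\bV_s-\bV_{t_1})/\sqrt{2\kappa}$. By (B1), $\int|\mathbf u_s|^2\ud s\le m$. Let $\tilde\Pb$ have the density $\mathcal Z=\exp(-\int\mathbf u\cdot\mathrm d\mathbf B-\frac12\int|\mathbf u|^2)$ with respect to $\Pb$. By Girsanov's theorem, $\tilde{\mathbf B}=\mathbf B+\int\mathbf u$ is a Brownian motion under $\tilde\Pb$. Moreover $\tilde\E\mathcal Z^{-2}\le e^m$. The process
\[
\tilde\bX_s=\bX_{t_1}+(s-t_1)\bV_{t_1}+\sqrt{2\kappa}\,(\tilde{\mathbf B}_s-\tilde{\mathbf B}_{t_1})
\]
agrees with $\bX$ up to time $\sigma$.

If $t_1=0$, then under $\tilde\Pb$ and given $\bV_0$, the path $\tilde\bX|_I$ has the law of $\mathbf Y$. If $t_1>0$, then given $\cF_{t_1}$ its law has a density with respect to that of $\mathbf Y$ which is at most
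\[
\Big(1+\sum_{k\in\Z_L}e^{-\gamma_kT_0}\Big)^N\le(1+Ce^{-R})^N\le2.
\]
In both cases $\E G^m=\tilde\E[\mathcal Z^{-1}G^m]\le e^{m/2}\big(2\sup_{\mathbf v}\E\,G(\mathbf v,\mathbf Y)^{2m}\big)^{1/2}$. Take the $m$-th root.
\end{proof}

Split $K=K^<+K^>$ into its Fourier modes $|k|\le\Lambda$ and $|k|>\Lambda$. Writing $|x|$ for the distance to the origin on the torus, we have $|K^>(x)|\lesssim|x|^{-2}+\Lambda^2$. For paths $\mathbf Y$ and $s\in I$, define the short-range impulse
\[
J^i_s(\mathbf Y)=\frac1N\sum_{j\ne i}h^{ij}_s,\qquad h^{ij}_s=\int_{t_0}^sK^>(Y^i_r-Y^j_r)\ud r.
\]

\begin{lem}[Short-range impulses of independent particles]\label{lem:free}
Let $M=2m$, let $|c^i|\le1$ be constants, and let $k\in\Z_L\cup\{0\}$ with $|k|\le\Lambda$. Uniformly in $\mathbf v$ and $s\in I$,
\[
\Big\|\sup_{r\in I}|J^i_r(\mathbf Y)|\Big\|_{L^M}\lesssim\frac{M}{\sqrt{N\Lambda}},\qquad
\Big\|\frac1N\sum_ic^ie^{-\ii k\cdot Y^i_s}J^i_s(\mathbf Y)\Big\|_{L^M}\lesssim\frac{M^2}{N\sqrt\Lambda}.
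\]
\end{lem}

\begin{proof}
{\bf Step 1: One pair.} The difference $Y^i-Y^j$ is a stationary diffusion with generator $2\kappa\Delta+(v^i-v^j)\cdot\nabla$. The drift part is skew-adjoint, and Hardy's inequality gives $\int|x|^{-2}F^2\le C\int(|\nabla F|^2+F^2)$. The $L^2$ estimate for the Feynman--Kac equation, applied to truncations of the potential, therefore yields
\[
\E\exp\Big(c\kappa\int_I|Y^i_r-Y^j_r|^{-2}\ud r\Big)\le e^{C\kappa T_0}.
\]
Consequently,
\begin{equation}\label{eq:pair-moment}
\Big\|\int_I|K^>(Y^i_r-Y^j_r)|\ud r\Big\|_{L^M}\lesssim M+\Lambda^2.
\end{equation}
Given the path $Y^i$, the variables $h_s^{ij}$, $j\ne i$, are independent and centered. Expanding in Fourier series, with a mollification and Fatou's lemma in case (C), we get the deterministic bound
\[
\E\big[|h^{ij}_s|^2\,\big|\,Y^i\big]\le\sum_{|l|>\Lambda}|l|^2w(l)^2\iint_{I^2}e^{-\kappa|l|^2|r-r'|}\ud r\ud r'\lesssim\Lambda^{-1}.
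\]

{\bf Step 2: One particle.} For independent centered variables, Rosenthal's inequality \cite{JSZ} reads
\[
\Big\|\sum_j\xi_j\Big\|_{L^M}\le CM\Big[\Big(\sum_j\E|\xi_j|^2\Big)^{1/2}+\Big(\sum_j\E|\xi_j|^M\Big)^{1/M}\Big].
\]
For non-negative variables it holds with $\sum_j\E\xi_j$ in place of the first term. We apply it conditionally on $Y^i$. Since $N^{1/M}\le C$, for any set $\mathcal S$ of indices different from $i$ we obtain
\begin{equation}\label{eq:rosenthal}
\Big\|\sum_{j\in\mathcal S}h^{ij}_s\Big\|_{L^M}\lesssim M\big(\sqrt{N/\Lambda}+M+\Lambda^2\big)\lesssim M\sqrt{N/\Lambda}.
\end{equation}
Next let $I'\subset I$ be an interval of length at most $N^{-2}$. The conditional mean of $\int_{I'}|K^>(Y^i_r-Y^j_r)|\ud r$ is $\lesssim\Lambda^2N^{-2}$. By the non-negative version of the inequality and \eqref{eq:pair-moment}, the sum of these variables over $j$ also satisfies the bound \eqref{eq:rosenthal}. Taking a maximum over a grid of mesh $N^{-2}$ costs a factor $(CN^2T_0)^{1/M}\le C$. This proves the first estimate.

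{\bf Step 3: The double sum.} Let $H^{ij}=c^ie^{-\ii k\cdot Y^i_s}h^{ij}_s$. Averaging over the starting point of $Y^j$ gives zero, because $K^>$ has mean zero. Averaging over the starting point of $Y^i$ also gives zero, because $K^>$ has no Fourier mode $k$. Thus $\sum_{j<i}H^{ij}$ is a martingale difference sequence in $i$, and so is $\sum_{j>i}H^{ij}$ in the reverse order. Burkholder's inequality, with constant $CM$, and \eqref{eq:rosenthal} give
\[
\Big\|\sum_{i\ne j}H^{ij}\Big\|_{L^M}\lesssim M\sqrt N\cdot M\sqrt{N/\Lambda}.
\]
Dividing by $N^2$ proves the second estimate.
\end{proof}

We return to the interacting system. For $k\in\Z_L\cup\{0\}$, define
\[
\eta_k(s,\varphi)=\frac1N\sum_ie^{-\ii k\cdot X^i_s}\varphi(V^i_s),\qquad\rho_k(s)=\eta_k(s,1),\qquad E_k(s)=-\ii\,w(k)\,k\,\rho_k(s),
\]
with $E_0=0$. Thus $\eta_0=\mu$. For $s\in I$, put $J^i_s=J^i_s(\bX)$ and $U^i_s=V^i_s-J^i_s$. Since $K^<(0)=0$,
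\begin{equation}\label{eq:U}
\ud U^i_s=\sum_{|l|\le\Lambda}E_l(s)e^{\ii l\cdot X^i_s}\ud s,\qquad\ud X^i_s=(U^i_s+J^i_s)\ud s+\sqrt{2\kappa}\ud B^i_s.
\end{equation}
We also need the following quantities, which depend on the window $I$:
\begin{gather*}
\tilde\eta_k(s,\varphi)=\frac1N\sum_ie^{-\ii k\cdot X^i_s}\varphi(U^i_s),\qquad
\cJ_k(s,\varphi)=\frac1N\sum_iJ^i_se^{-\ii k\cdot X^i_s}\varphi(U^i_s),\\
G_{l,l'}(s,s')=\frac1N\sum_ie^{\ii l\cdot\tilde X^i_s-\ii l'\cdot\tilde X^i_{s'}}.
\end{gather*}

\begin{lem}[Preliminary bounds]\label{lem:rough}
For every $p<\infty$ and $s,s'\in I$,
\begin{align}
\Big\|\sup_{r\in I,\,r\le\sigma}|\bJ_r|\Big\|_{L^p}&\lesssim D\Lambda^{-1/2}\le1,\label{eq:rough-J}\\
[\tilde\eta_k(s,e_\xi)]_{p,s}&\lesssim\jb\xi\sqrt{D/N},&&k\ne0,\label{eq:rough-eta}\\
[\cJ_k(s,e_\xi)]_{p,s}+[(\eta_k-\tilde\eta_k)(s,e_\xi)]_{p,s}&\lesssim\jb\xi^2D^2N^{-1}\Lambda^{-1/2},&&0\le|k|\le\Lambda,\label{eq:rough-cJ}\\
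\big\|\big(|G_{l,l'}(s,s')|-\one_{l=l'}e^{-\gamma_l|s-s'|}\big)_+\big\|_{L^p}&\lesssim\sqrt{D/N},&&l,l'\in\Z_L.\label{eq:rough-G}
\end{align}
\end{lem}

\begin{proof}
Note that $p\le m\lesssim D$ for large $N$. Lemmas \ref{lem:girsanov} and \ref{lem:free} give \eqref{eq:rough-J}. Together with (B1), this implies
\begin{equation}\label{eq:U-frozen}
[\,|\bU_s-\bV_{t_0}|+|\bU_s-\bV_{t_1}|\,]_{p,s}\lesssim\sqrt D.
\end{equation}

An average of $N$ independent centered variables bounded by $2$ has $L^{2m}$ norm at most $C\sqrt{m/N}$. With Lemma \ref{lem:girsanov}, this proves \eqref{eq:rough-G}. It also proves \eqref{eq:rough-eta}, once $U^i_s$ is replaced by $V^i_{t_1}$. That replacement costs at most $|\xi|N^{-1/2}|\bU_s-\bV_{t_1}|$.

In $\cJ_k$, the same replacement costs at most $|\xi|N^{-1}|\bJ_s||\bU_s-\bV_{t_1}|$. The remaining term is covered by Lemma \ref{lem:free} with $c^i=e_\xi(v^i)$. Finally, Taylor's formula gives
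\[
|(\eta_k-\tilde\eta_k)(s,e_\xi)+\ii\xi\cdot\cJ_k(s,e_\xi)|\le|\xi|^2|\bJ_s|^2/N,
\]
which completes the proof of \eqref{eq:rough-cJ}.
\end{proof}

\section{Law-of-large-numbers estimates}\label{sec:lln}

\subsection{Dual solutions and their covariance}

For an admissible $\nu$ and $k\in\Z_L$, the dual of the linearized dynamics of the mode $k$ is
\begin{equation}\label{eq:dual}
\p_s\varphi_s=-(\gamma+\ii k\cdot v)\varphi_s+\lambda(s),\qquad\lambda(s)=-\ii\,w(k)\,k\cdot\jb{\nu,\nabla\varphi_s}.
\end{equation}
We denote its solution by $\varphi_s=\mathcal U_k(s)\varphi_0$.

\begin{lem}[Dual solutions]\label{lem:dual}
We have $\mathcal U_k(s)e_\xi=\int e_{\xi'}\,\pi_s(\mathrm d\xi')$, where $|\pi_s|\le\bar\pi_s$ for a measure $\bar\pi_s$ that does not depend on $\nu$. Uniformly in $k$,
\[
\int\jb{\xi'}^j\,\bar\pi_s(\mathrm d\xi')\lesssim\jb\xi^{1+j}e^{-\gamma s/4},\qquad j=0,1,2.
\]
\end{lem}

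\begin{proof}
Duhamel's formula gives
\[
\varphi_s=e^{-\gamma s}e_{\xi+ks}+\int_0^s\lambda(s-r)e^{-\gamma r}e_{kr}\ud r.
\]
Substituting this into the definition of $\lambda$, we obtain the Volterra equation $\lambda+\mathcal K*\lambda=\lambda_0$, where
\[
\mathcal K(s)=w|k|^2s\,e^{-\gamma s}\hat\nu(ks),\qquad\lambda_0(s)=-w\,k\cdot(\xi+ks)\,e^{-\gamma s}\hat\nu(\xi+ks).
\]
Let $\sharp$ denote multiplication by $e^{\gamma s/2}$. Since $|w|\jb k^2\le C$, the norms of $\mathcal K^\sharp$ and $\lambda_0^\sharp$ in $L^1\cap L^\infty(\R_+)$ are $\lesssim1$ and $\lesssim\jb\xi$, respectively. By \eqref{eq:dielectric},
\[
1+\int_0^\infty e^{\ii\omega s}\mathcal K^\sharp(s)\ud s=\epsilon[\nu]\big(k,\omega/|k|+\ii\delta/2\big),
\]
and this has modulus at least $c_0/2$ for $\im\omega\ge0$. The Paley--Wiener theorem yields $\|\lambda^\sharp\|_{L^2}\le C\|\lambda_0^\sharp\|_{L^2}$. The Volterra equation and the Cauchy--Schwarz inequality then give $\|\lambda^\sharp\|_{L^\infty}\lesssim\jb\xi$. Hence we can take
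\[
\bar\pi_s=CR^{r_0}\jb\xi\,e^{-\gamma s/2}\Big(\dirac_{\xi+ks}+\int_0^se^{-\gamma r/2}\dirac_{kr}\ud r\Big)
\]
with an absolute exponent $r_0$. The moment bounds follow from $\gamma^{-1}+|k|\gamma^{-1}\lesssim1$.
\end{proof}

The next identity is where the collision kernel appears. Let $Q_N^<$ be the operator $Q_N$ with $\fm$ restricted to $|k|\le\Lambda$, and put
\[
\mathcal I_k(\varphi)=2\gamma\int_0^\infty\big\langle\nu,\ \mathcal U_k(s)\varphi\;\overline{\mathcal U_k(s)1}\big\rangle\ud s.
\]

\begin{lem}[Covariance identity]\label{lem:covariance}
For every admissible $\nu$ and every finite linear combination $\psi$ of plane waves,
\[
\frac1N\sum_{0<|k|\le\Lambda}\ii\,w(k)\,\mathcal I_k(k\cdot\nabla\psi)=\frac1{t_N}\jb{Q_N^<(\nu),\psi}.
\]
\end{lem}

\begin{proof}
By linearity we may take $\psi$ real. The terms $k$ and $-k$ are then complex conjugates, so only real parts matter. For $\omega\in\R$ put
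\[
u=\omega/|k|,\qquad\epsilon=\epsilon[\nu](k,u+\ii\delta),\qquad
\mathsf r(v)=\frac1{\gamma+\ii(k\cdot v-\omega)},\qquad\mathsf p(v)=\frac{P_\delta(u-\theta\cdot v)}{|k|}.
\]
Then
\[
\gamma|\mathsf r|^2=\re\mathsf r=\pi\mathsf p,\qquad\epsilon=1+w|k|^2\jb{\nu,\mathsf r^2},\qquad\im\epsilon=-\pi w\,(P_\delta\nu_\theta)'(u).
\]

Let a tilde denote the transform $\int_0^\infty e^{\ii\omega s}\cdot\ud s$, and let $\varphi=k\cdot\nabla\psi$. By \eqref{eq:dual}, the transform of $\mathcal U_k(s)\varphi$ is $\mathsf r(\varphi+\tilde\lambda)$. Since $k\cdot\nabla\mathsf r=-\ii|k|^2\mathsf r^2$, the equation for $\lambda$ becomes
\[
\epsilon\,\tilde\lambda=-\ii w\jb{\nu,k\cdot\nabla(\mathsf r\varphi)}.
\]
The same computation shows that the transform of $\mathcal U_k(s)1$ is $\mathsf r/\epsilon$. Plancherel's theorem now gives
\[
\mathcal I_k(\varphi)=\int_\R\Big(\epsilon\jb{\nu,\mathsf p\varphi}-\ii w\jb{\nu,\mathsf p}\jb{\nu,k\cdot\nabla(\mathsf r\varphi)}\Big)\frac{\mathrm d\omega}{|\epsilon|^2}.
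\]
By admissibility, $|\epsilon|^{-2}=\Gamma(\epsilon)$. Therefore
\begin{align*}
\re\big(\ii w\,\mathcal I_k(\varphi)\big)
&=\pi w^2\int_\R\Big((P_\delta\nu_\theta)'(u)\jb{\nu,\mathsf p\varphi}+\frac{P_\delta\nu_\theta(u)}{|k|}\jb{\nu,k\cdot\nabla(\mathsf p\varphi)}\Big)\Gamma(\epsilon)\ud\omega\\
&=\pi w^2|k|\,\Big\langle\nu,\ (P_\delta\sfb_k)(\theta\cdot v)\,\theta\cdot\nabla\psi+\theta\cdot\nabla\big[(P_\delta\sfa_k)(\theta\cdot v)\,\theta\cdot\nabla\psi\big]\Big\rangle.
\end{align*}
Sum over $k$ and use $t_N=N/(L^3Z)$.
\end{proof}

\subsection{The fluctuation field}

Given $t\ge0$, let $t_0=(t-T_0)_+$. On the event $\{t_0<\sigma\}\in\cF_{t_0}$, the measure $\nu=\mu_{t_0}$ is admissible. We set $\varphi_s=\mathcal U_k(s)e_\xi$ on this event, and $\varphi_s=0$ outside it. Define
\[
W_k(t,\xi)=-\frac{\ii\sqrt{2\kappa}}N\sum_j\int_{t_0}^te^{-\ii k\cdot X^j_s}\,\varphi_{t-s}(V^j_{t_0})\,k\cdot\mathrm dB^j_s.
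\]
The velocities in this integral are frozen at time $t_0$, so its bracket is $\cF_{t_0}$-measurable. The Burkholder--Davis--Gundy inequality and Lemma \ref{lem:dual} give
\begin{equation}\label{eq:W}
\|W_k(t,\xi)\|_{L^p}\lesssim\jb\xi N^{-1/2}.
\end{equation}

\begin{lem}[Martingale representation]\label{lem:representation}
Let $0<|k|\le\Lambda$ and $p<\infty$. For $t\ge T_0$,
\begin{equation}\label{eq:representation}
[\eta_k(t,e_\xi)-W_k(t,\xi)]_{p,t}\lesssim\jb\xi^3\Lambda^2D/N.
\end{equation}
For all $t\ge0$,
\begin{equation}\label{eq:sharp}
[\eta_k(t,e_\xi)]_{p,t}\lesssim\jb\xi^3N^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
We work on the window starting at $t_0$ and apply It\^o's formula to $s\mapsto\tilde\eta_k(s,\varphi_{t-s})$. Use \eqref{eq:U}, \eqref{eq:dual} and the identity $\lambda(t-s)\rho_k(s)=E_k(s)\cdot\jb{\nu,\nabla\varphi_{t-s}}$. On $\{t<\sigma\}$ we obtain
\begin{align*}
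\tilde\eta_k(t,e_\xi)={}&\eta_k(t_0,\varphi_{t-t_0})+W_k'
-\ii\int_{t_0}^tk\cdot\cJ_k(s,\varphi_{t-s})\ud s\\
&+\int_{t_0}^t\sum_{|l|\le\Lambda,\ l\ne k}E_l(s)\cdot\tilde\eta_{k-l}(s,\nabla\varphi_{t-s})\ud s
+\int_{t_0}^tE_k(s)\cdot\jb{\tilde\eta_0(s)-\nu,\nabla\varphi_{t-s}}\ud s.
\end{align*}
Here $W_k'$ is the integral $W_k$ with $V^j_{t_0}$ replaced by $U^j_s$.

We estimate the terms in the norm $[\cdot]_{p,t}$. The function $\varphi$ is random, but the majorant $\bar\pi$ in Lemma \ref{lem:dual} is not. Minkowski's inequality thus reduces each estimate to the case of a plane wave.
\begin{itemize}
\item By \eqref{eq:rough-cJ}, the term with $\cJ_k$ is $\lesssim\jb\xi^3\Lambda^{1/2}D^2/N$. The same bound holds for $(\eta_k-\tilde\eta_k)(t,e_\xi)$.
\item By \eqref{eq:rough-eta}, \eqref{eq:sums} and H\"older's inequality, the sum over $l\ne k$ is $\lesssim\jb\xi^3\Lambda^2D/N$.
\item The last integrand is at most $|E_k|\,\|\nabla^2\varphi_{t-s}\|_\infty N^{-1/2}|\bU_s-\bV_{t_0}|$. By \eqref{eq:rough-eta} and \eqref{eq:U-frozen}, this term is $\lesssim\jb\xi^3D/N$.
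\item The difference $W_k'-W_k$, stopped at $\sigma$, has bracket at most
\[
\frac{2\gamma}{N^2}\int_{t_0}^t\one_{s<\sigma}\|\nabla\varphi_{t-s}\|_\infty^2|\bU_s-\bV_{t_0}|^2\ud s.
\]
It is therefore $\lesssim\jb\xi^2\sqrt D/N$.
\end{itemize}
All these bounds are dominated by the right-hand side of \eqref{eq:representation}.

If $t\ge T_0$, then $|\eta_k(t_0,\varphi_{T_0})|\lesssim\jb\xi e^{-R/4}$, which proves \eqref{eq:representation}. If $t<T_0$, then $t_0=0$. Given $\bV_0$, the term $\eta_k(0,\varphi_t)$ is an average of independent centered variables of size $\lesssim\jb\xi$. In both cases \eqref{eq:sharp} follows from \eqref{eq:W}, because $\Lambda^2D/N\le N^{-1/2}$.
\end{proof}

We can now improve condition (B1).

\begin{prop}[Velocity increments]\label{prop:increments}
With probability at least $1-C/N$, we have $|\bV_t-\bV_s|^2\le D/2$ for all $s,t\le\sigma$ with $|t-s|\le2T_0$.
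\end{prop}

\begin{proof}
Fix a window $I=[t_0,t_0+T_0]$, and let $I_\sigma=I\cap[0,\sigma)$. By \eqref{eq:U}, for all $s\in I$ with $s\le\sigma$,
\[
|\bU_s-\bU_{t_0}|^2\le N\sum_{|l|,|l'|\le\Lambda}\iint_{I_\sigma^2}|E_l(r)|\,|E_{l'}(r')|\,|G_{l,l'}(r,r')|\ud r\ud r'.
\]
By \eqref{eq:sharp}, $[E_l(r)]_{p,r}\lesssim|l||w(l)|N^{-1/2}$. Using \eqref{eq:rough-G} and \eqref{eq:sums}, the right-hand side has $L^p$ norm
\[
\lesssim\sum_l\frac{|l|^2w(l)^2}{\gamma_l}+\Lambda^4\sqrt{D/N}\lesssim1.
\]
Together with \eqref{eq:rough-J}, this shows that $\sup_{s\in I,\,s\le\sigma}|\bV_s-\bV_{t_0}|$ has $L^p$ norm at most $C_pD^{1/4}$, for every $p$. By Markov's inequality, it exceeds $\sqrt D/10$ with probability at most $CN^{-3}$.

Take the union over the windows with $t_0\in T_0\mathbb N$ and $t_0\le t_NT$. An interval of length $2T_0$ is covered by three such windows, and $(6/10)^2<1/2$.
\end{proof}

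\subsection{The equation for the empirical measure}

Define the residual
\begin{equation}\label{eq:residual}
\cR_t=\mu_t-f_0-\frac1{t_N}\int_0^tQ_N(\mu_s)\ud s.
\end{equation}

\begin{prop}[Law of large numbers on the kinetic scale]\label{prop:lln}
We have
\[
\E\sup_{t\le\sigma}\|\cR_t\|_{H^{-6}(\R^3)}^2\lesssim N^{-3/50}.
\]
\end{prop}

\begin{proof}
Since $\int\jb\xi^{-4}\ud\xi<\infty$, it suffices to prove that for each $\xi$,
\begin{equation}\label{eq:goal}
\Big\|\sup_{t\le\sigma}|\hat\cR_t(\xi)|\Big\|_{L^2}\lesssim\jb\xi^4N^{-3/100}.
\end{equation}
The initial fluctuation $\hat\mu_0(\xi)-\hat f_0(\xi)$ has $L^2$ norm at most $N^{-1/2}$. By (B1) and \eqref{eq:coef-weak}, $\hat\cR_t(\xi)$ varies by $\lesssim\jb\xi^2\sqrt{D/N}$ over a time $T_0$ before $\sigma$. We may thus restrict the supremum to the multiples of $T_0$ that are smaller than $\sigma$.

{\bf Step 1: Removing the short-range force.} On a window $I=[t_0,t_0+T_0]$, equation \eqref{eq:U} gives
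\[
\hat\mu_{t_0+T_0}(\xi)-\hat\mu_{t_0}(\xi)=(\eta_0-\tilde\eta_0)(t_0+T_0,e_\xi)+\int_I\sum_{0<|k|\le\Lambda}w(k)\,(k\cdot\xi)\,\overline{\rho_k(s)}\,\tilde\eta_k(s,e_\xi)\ud s.
\]
We drop the first term and replace $\tilde\eta_k$ by $\eta_k$ in the second. By \eqref{eq:rough-cJ}, \eqref{eq:sharp} and $\Lambda^2N^{-1/2}\le1$, the error is $\lesssim\jb\xi^3D^2N^{-1}\Lambda^{-1/2}$ per window. There are $\lesssim N$ windows, so the total error is
\[
\lesssim\jb\xi^3D^2\Lambda^{-1/2}=\jb\xi^3N^{-3/100}.
\]
It remains to compare the time integrals of $t_N^{-1}\jb{Q_N(\mu_s),e_\xi}$ and of
\[
\Phi(s)=\sum_{0<|k|\le\Lambda}w(k)\,(k\cdot\xi)\,\overline{\rho_k(s)}\,\eta_k(s,e_\xi).
\]
By \eqref{eq:sharp} and \eqref{eq:coef-weak}, the times $s<T_0$ contribute $\lesssim\jb\xi^4\Lambda^2/N$.

{\bf Step 2: Identifying the mean flux.} For $s\ge T_0$ put
\[
\Psi(s)=\sum_{0<|k|\le\Lambda}w(k)\,(k\cdot\xi)\,\overline{W_k(s,0)}\,W_k(s,\xi),\qquad\bar\Psi(s)=\E[\Psi(s)\,|\,\cF_{s-T_0}].
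\]
By Lemma \ref{lem:representation} and \eqref{eq:W},
\begin{equation}\label{eq:Psi}
[\Phi(s)-\Psi(s)]_{2,s}\lesssim\jb\xi^4\Lambda^4DN^{-3/2},\qquad\|\Psi(s)\|_{L^2}\lesssim\jb\xi^2\Lambda^2/N.
\end{equation}
After integration in time, the first error is $\lesssim\jb\xi^4\Lambda^4DN^{-1/2}=\jb\xi^4N^{-9/100}$.

On $\{s-T_0<\sigma\}$, with $\nu=\mu_{s-T_0}$, It\^o's isometry gives exactly
\[
\bar\Psi(s)=\frac1N\sum_{0<|k|\le\Lambda}\ii\,w(k)\,2\gamma\int_0^{T_0}\big\langle\nu,\ \mathcal U_k(r)(k\cdot\nabla e_\xi)\;\overline{\mathcal U_k(r)1}\big\rangle\ud r.
\]
By Lemma \ref{lem:dual}, extending the integral to infinity causes an error $\lesssim\jb\xi^2e^{-R/2}$. Lemma \ref{lem:covariance} identifies the result as $t_N^{-1}\jb{Q_N^<(\nu),e_\xi}$. For $s<\sigma$, condition (B1) gives $d(\nu,\mu_s)\le\sqrt{D/N}$. Lemma \ref{lem:coefficients} therefore yields
\[
\one_{s<\sigma}\big|\bar\Psi(s)-t_N^{-1}\jb{Q_N(\mu_s),e_\xi}\big|\lesssim\jb\xi^3N^{-1}\big(\Lambda^{-1}+\sqrt{D/N}\big).
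\]
The time integral of this error is $\lesssim\jb\xi^3N^{-1/10}$.

{\bf Step 3: Averaging the fluctuations.} For each fixed $r\in[0,T_0)$, the variables $(\Psi-\bar\Psi)(r+jT_0)$, $j\ge1$, are martingale differences for the filtration $(\cF_{r+jT_0})_j$. Apply Doob's inequality and \eqref{eq:Psi}, and then integrate in $r$. We get
\[
\Big\|\sup_{t\le t_NT}\Big|\int_{T_0}^t(\Psi-\bar\Psi)(s)\ud s\Big|\Big\|_{L^2}\lesssim\sqrt N\,\jb\xi^2\Lambda^2/N=\jb\xi^2N^{-3/10}.
\]
Adding the errors of the three steps proves \eqref{eq:goal}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorems \ref{the:coulomb} and \ref{the:LB}]
Let $\Omega_0$ be the event on which the conclusion of Proposition \ref{prop:increments} holds and
\[
\sup_{t\le\sigma}\|\cR_t\|_{H^{-6}}\le N^{-1/50}.
\]
By Proposition \ref{prop:lln}, $\Pb(\Omega_0^c)\lesssim N^{-1/50}$. We work on $\Omega_0$ and show that $\sigma=t_NT$. Below, $\tau\le\sigma/t_N$ and $\cL_\tau=\cL[\mu_{t_N\tau}]$.

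{\bf Step 1: From $H^{-8}$ to the distance $d$.} Let $\nu$ be a probability measure and $h$ a probability density with $\|h\|_{0,2}\le C$. If $\Delta=\|\nu-h\|_{H^{-8}}\le1$, we claim that
\begin{equation}\label{eq:interpolation}
d(\nu,h)\le C\Delta^{1/21}.
\end{equation}
Indeed, for $r\ge1$ the mass of $h$ outside the ball of radius $r$ is at most $Cr^{-1/2}$. Testing with a smooth cutoff shows that the mass of $\nu$ outside the ball of radius $2r$ is at most $Cr^{-1/2}+Cr^{3/2}\Delta$. A test function for $d$, mollified at scale $1/r$ and cut off at radius $3r$, has $H^8$ norm at most $Cr^{10}$. Hence $d(\nu,h)\le Cr^{-1/2}+Cr^{10}\Delta$, and we choose $r=\Delta^{-2/21}$.

Since $\cR_0=\mu_0-f_0$, estimate \eqref{eq:interpolation} shows that (B2) holds at time $0$. Thus $\sigma>0$.

{\bf Step 2: Uniform regularity of $\bar f$.} By (B3), $\|\bar f_\tau\|_{11,2}\le C$. By (B2) and \eqref{eq:coef-weak},
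\begin{equation}\label{eq:coef-close}
\|\cC[\mu_{t_N\tau}]-\cC[\bar f_\tau]\|_{C_b^{12}}\le CN^{-1/4000}.
\end{equation}
So \eqref{eq:coef-high} bounds the coefficients of $\cL_\tau$ in $C_b^9$ by a constant. Lemma \ref{lem:elliptic} gives $\cD_{s,4}(h)\ge c\|\nabla h\|_{s,2}^2$ for all $h$ and $s$.

Estimate \eqref{eq:energy-low} and Gr\"onwall's inequality yield $\|\bar f_\tau\|_{8,6}\le C$. Then \eqref{eq:energy-top}, \eqref{eq:coef-high} and \eqref{eq:coef-close} give
\[
\frac12\frac{\mathrm d}{\mathrm d\tau}\|\bar f\|_{12,4}^2\le-c\|\bar f\|_{13,2}^2+C\|\bar f\|_{12,4}^2+C\big(1+\|\bar f\|_{12,2}+\varpi\|\bar f\|_{13,2}\big)\|\bar f\|_{13,2}.
\]
Since $\varpi$ is small, the first term absorbs all the factors $\|\bar f\|_{13,2}$. We conclude that
\begin{equation}\label{eq:fbar-bound}
\|\bar f_\tau\|_{12,4}\le C.
\end{equation}

{\bf Step 3: Comparing $\mu$ with $\bar f$ by duality.} By \eqref{eq:fbar} and \eqref{eq:residual}, the distribution $\Xi_\tau=\mu_{t_N\tau}-\bar f_\tau-\cR_{t_N\tau}$ solves
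\[
\p_\tau\Xi_\tau=\cL_\tau(\Xi_\tau+\cR_{t_N\tau}),\qquad\Xi_0=0.
\]
Fix $\tau$ and a Schwartz function $\psi$. Solve $\p_s\psi_s+\cL_s^*\psi_s=0$ on $[0,\tau]$ with $\psi_\tau=\psi$. By Lemma \ref{lem:energy}, $\|\psi_s\|_{H^8}\le C\|\psi\|_{H^8}$. The argument is pathwise, so it does not matter that $\psi_s$ is not adapted. We obtain
\[
\jb{\mu_{t_N\tau}-\bar f_\tau,\psi}=\jb{\cR_{t_N\tau},\psi}+\int_0^\tau\jb{\cR_{t_Ns},\cL_s^*\psi_s}\ud s\le CN^{-1/50}\|\psi\|_{H^8}.
\]
By \eqref{eq:interpolation},
\begin{equation}\label{eq:B2-improved}
d(\mu_{t_N\tau},\bar f_\tau)\le CN^{-1/1050}.
\end{equation}

{\bf Step 4: Comparing $\bar f$ with $f$.} The difference $h=\bar f-f$ vanishes at $\tau=0$ and satisfies
\[
\p_\tau h=\cL_\tau h+(\cL_\tau-\cL[f])f+\big(Q_N(f)-\p_\tau f\big).
\]
Take the scalar product with $h$ for $\|\cdot\|_{0,4}$. For the first term we use \eqref{eq:energy-low}. In the second we integrate by parts and use \eqref{eq:product}, \eqref{eq:coef-diff} and \eqref{eq:coef-close}. This gives
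\begin{align*}
\frac12\frac{\mathrm d}{\mathrm d\tau}\|h\|_{0,4}^2\le{}&-c\|h\|_{1,2}^2+C\|h\|_{0,4}^2+\fe_N\|h\|_{0,4}\\
&+C\|f\|_{3,6}\|h\|_{1,2}\big(N^{-1/4000}+\|h\|_{0,2}+\varpi\|h\|_{1,2}\big).
\end{align*}
For small $\varpi$, Gr\"onwall's inequality yields
\begin{equation}\label{eq:stability}
\|\bar f_\tau-f_\tau\|_{0,4}\le C\big(\fe_N+N^{-1/4000}\big).
\end{equation}
Interpolating with \eqref{eq:fbar-bound}, we get $\|\bar f_\tau-f_\tau\|_{11,2}\le C(\fe_N+N^{-1/4000})^{1/12}$. By Lemma \ref{lem:consistency}, this is at most $c_1/2$ when $\kappa$ is small.

{\bf Step 5: Conclusion.} Proposition \ref{prop:increments}, estimate \eqref{eq:B2-improved} and Step 4 show that (B1), (B2) and (B3) all hold strictly at time $\sigma$. Hence $\sigma=t_NT$ on $\Omega_0$. Since $d(\bar f,f)\le\|\bar f-f\|_{L^1}\le C\|\bar f-f\|_{0,4}$, estimates \eqref{eq:B2-improved} and \eqref{eq:stability} give
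\[
\E\sup_{\tau\le T}d(\mu_{t_N\tau},f_\tau)\le C\big(\fe_N+N^{-1/4000}\big)+2\,\Pb(\Omega_0^c)\le C(\fe_N+\kappa).
\]
In the last step we used $\kappa\ge N^{-\alpha}\ge N^{-1/4000}$. Both theorems now follow from Lemma \ref{lem:consistency}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chaos}]
The Landau solution is regular on $[0,T]$, so we only have to check \eqref{eq:penrose}. Since $|k|\ge1$, it follows from \eqref{eq:chi-bound} when $g$ is small.

Suppose that $f_0$ is radial and positive. Then so is $f_\tau$, and we write $f_\tau(v)=F(|v|)$. Each of its marginals has derivative $-2\pi uF(|u|)$. Therefore
\[
\chi_\theta[f_\tau](\zeta)=2\pi\int_\R\frac{u^2F(|u|)}{u^2-\zeta^2}\ud u.
\]
For $\im\zeta>0$, this number is real only when $\zeta$ is purely imaginary, and it is then positive. On the real axis its imaginary part is $2\pi^2uF(|u|)$, which vanishes only at $u=0$, where again $\chi_\theta>0$. Hence $1+w\chi_\theta\ne0$ on the closed upper half-plane for all $w\in[0,g]$. The function $\chi_\theta[f_\tau](\zeta)$ is continuous in $(\tau,\zeta)$ and tends to zero as $|\zeta|\to\infty$, uniformly in $\tau\le T$. Compactness gives \eqref{eq:penrose}.

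Finally, let $\psi_1,\dots,\psi_j$ be test functions for the distance $d$. By exchangeability,
\[
\Big|\E\prod_{i=1}^j\psi_i(V^i_{t_N\tau})-\prod_{i=1}^j\jb{f_\tau,\psi_i}\Big|\le\frac{2j^2}N+j\,\E\,d(\mu_{t_N\tau},f_\tau),
\]
and the right-hand side tends to zero.
\end{proof}

\end{document}
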